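\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
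\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Rational Tate classes and Galois equidistribution]{Rational Tate classes on abelian varieties are Hodge classes, with an application to equidistribution of Galois orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mumford--Tate group of an abelian variety is, for every prime $\ell$, the smallest algebraic group over $\Q$ containing an open subgroup of the $\ell$-adic Galois image. In particular, a rational Betti class which is a Tate class for one prime is a Hodge class. This answers, for abelian varieties, a question of Deligne. The proof is a transcendence argument based on a zero estimate for Hecke points. Combined with the focusing criterion of homogeneous dynamics, it gives the equidistribution of Galois orbits in Hodge generic Hecke orbits at finitely many primes, without the Mumford--Tate conjecture.
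\end{abstract}

\maketitle

\section{Introduction}
Two groups act on the homology of an abelian variety over a number field. The Mumford--Tate group comes from the Hodge structure and is defined over $\Q$. The $\ell$-adic monodromy group comes from the Galois action and is defined over $\Q_\ell$. The Mumford--Tate conjecture predicts that they agree.

The two groups meet in the study of Hecke orbits. The Galois orbit of a point in a Hecke orbit is a translate of a compact piece of an orbit of the $\ell$-adic group, in a homogeneous space built from the rational group. The linear theorems of Richard and Shah~\cite{RS}, as developed by Richard and Zamojski~\cite{RZ}, show that such translates equidistribute unless they \emph{focus} on a subgroup defined over $\Q$. One of the motivations given in \cite{RS} is an equidistribution form of Pink's conjecture~\cite{Pink}, which Richard~\cite{These} had proved under a Mumford--Tate hypothesis. Without that hypothesis, Richard and Yafaev~\cite{RY1} obtained limit measures carried by real submanifolds, which need not be complex subvarieties. Dynamics cannot exclude these limits. One has to know which rational subgroups can contain a part of the Galois group. This article answers that question.

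\subsection{Terminological conventions}\label{conventions}
Let $A$ be an abelian variety over a finitely generated field $E\subset\C$. Put $V=H_1(A(\C),\Q)$, and let $x:\C^\times\to\GL(V_\R)$ be its Hodge structure. We write $M$ for the Mumford--Tate group of $x$, and $G=M^\der$. Let $\rho=(\rho_\ell)$ be the representation of $\Gal_E$ on $V\otimes\Af$, and let $H_\ell\subset\GL(V_{\Q_\ell})$ be the identity component of the Zariski closure of the image of $\rho_\ell$.

The \emph{rational hull} of an algebraic subgroup $J\subset\GL(V_{\Q_\ell})$ is the smallest algebraic $\Q$-subgroup $P\subset\GL(V)$ such that $J\subset P_{\Q_\ell}$.

\subsection{Statements of the main results}

\begin{theorem}[Rational Mumford--Tate theorem]\label{main}
For every $A$ and every prime $\ell$, the rational hull of $H_\ell$ is $M$.
\end{theorem}

\begin{corollary}\label{classes}
Fix one prime $\ell$.
\begin{enumerate}
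\item A class in $H^{2p}(A(\C),\Q(p))$ is a Hodge class if and only if its image in $\ell$-adic cohomology is fixed by an open subgroup of $\Gal_E$.
\item A subspace of $H^{p}(A(\C),\Q)$ is a Hodge substructure if and only if its $\Q_\ell$-span is stable under an open subgroup of $\Gal_E$.
\item The Mumford--Tate conjecture holds for $A$ at $\ell$ if and only if the Lie algebra of $H_\ell$ is spanned by elements of $\End(V)$.
\end{enumerate}
\end{corollary}

We deduce Theorem~\ref{main} from the next result, which is also the form needed in dynamics.

\begin{theorem}[Normality of rational hulls]\label{normal}
Let $J\subset M_{\Q_\ell}$ be a connected semisimple subgroup normalized by $H_\ell$. Then the rational hull of $J$ is a normal subgroup of $M$.
\end{theorem}

\subsubsection{About Theorem~\ref{main}}
The inclusion $H_\ell\subset M_{\Q_\ell}$ is due to Borovoi, Deligne and Piatetski-Shapiro; see \cite{Deligne}. It says that Hodge classes are Tate classes. As far as we know, the converse for rational classes had been proved only in cases where all Tate classes of the given degree are known to be combinations of Hodge classes. These include divisor classes, by Faltings~\cite{Faltings}, and the known cases of the Mumford--Tate conjecture, such as those of \cite{PinkMT,Vasiu}.

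Deligne asked in \cite[\S2]{Deligne} whether a class can be rational relative to every complex embedding without being absolutely Hodge. On an abelian variety it cannot. The Galois orbit of the $\ell$-adic component of such a class is countable, hence finite, and Corollary~\ref{classes} applies at each embedding.

We do not prove the Mumford--Tate conjecture. What remains of it is exactly the rationality in part~(3) of the corollary.

\subsubsection{About Theorem~\ref{normal}}
Let $P$ be the rational hull of $J$. Consider the abelian varieties obtained from $A$ by the elements of $J(\Q_\ell)$ with denominator $\ell^n$, each equipped with the transport of a fixed de~Rham basis. They give a Galois stable set of points of height $O(n)$. Since $P$ is defined over $\Q$, this set lies on finitely many orbits of $P(\R)$. If $P$ is smaller than its normal closure, the box principle gives an automorphic form of degree $n^{O(1)}$ which is extremely small on these orbits. By the product formula it vanishes on the whole set. A zero estimate then shows that its degree must be exponential in $n$, which is absurd.

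That Galois orbits may be confined to real orbits was observed in \cite{RY1}. The auxiliary function is of the kind introduced by Waldschmidt~\cite{Wald}. Analytic sets and height bounds were played against Galois orbits in \cite{BSY}. Here a fixed proportion of the conjugates lies on the analytic set, so that the degree of the points disappears from the product formula. The descending chain in the zero estimate is modelled on \cite{MW,Philippon}, and the use of degrees of Hecke translates goes back to Edixhoven and Yafaev~\cite{EY}.

\subsection{Equidistribution of Galois orbits}
Let $X$ be the $M(\R)$-conjugacy class of $x$, and let $K=\prod K_p\subset M(\Af)$ be compact open. Assume that $E$ contains the reflex field of $(M,X)$ and that $\rho(\Gal_E)\subset K$. For a finite set $\Sigma$ of primes put $\Q_\Sigma=\prod_{p\in\Sigma}\Q_p$.

\begin{theorem}[Galois equidistribution]\label{equi}
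Suppose that $M^\ad$ is $\Q$-simple. Let $y_n=[x,g_n]$, with $g_n\in M(\Q_\Sigma)$, be pairwise distinct points of $\mathrm{Sh}_K(M,X)(\C)$. Let $\mu_n$ be the uniform probability measure on $\Gal_E\cdot y_n$. Then every weak limit of $(\mu_n)$ is a probability measure, and its restriction to each connected component is a multiple of the invariant volume.
\end{theorem}

For example, let $A$ be principally polarized with $M=\GSp_{2g}$. Take any sequence of distinct points of $\cA_g$ related to $A$ by polarized isogenies whose degrees have all their prime factors in $\Sigma$. Then their Galois orbits equidistribute in $\cA_g(\C)$ for the Siegel measure. Zariski density of such sequences is known for arbitrary degrees \cite{RY2}. We do not treat equidistribution when infinitely many primes occur.

\section{Preliminaries}

\subsection{Results used without proof}

\subsubsection{Galois representations}\label{galois}
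After a finite extension of $E$ one has $\rho(\Gal_E)\subset M(\Af)$ \cite{Deligne}. The group $H_\ell$ surjects onto $(M/G)_{\Q_\ell}$ \cite{Vasiu,UY}. By Faltings~\cite{Faltings,FW}, $H_\ell$ acts semisimply on $V_{\Q_\ell}$ and has the same commutant as $M_{\Q_\ell}$. The two groups therefore span the same subalgebra of $\End(V_{\Q_\ell})$. It follows that every connected group between $H_\ell$ and $M_{\Q_\ell}$ is reductive, and that the centralizer of $H_\ell$ in $M_{\Q_\ell}$ is the centre of $M_{\Q_\ell}$. In particular $H_\ell^\der$ has finite centralizer in $G_{\Q_\ell}$.

\subsubsection{Monodromy}\label{monodromy}
Consider a polarizable integral variation of Hodge structure on a smooth connected complex variety. Its connected algebraic monodromy group is normal in the derived group of the generic Mumford--Tate group. On the universal cover, the Hodge structures of the variation lie in a single orbit of the real points of this monodromy group. See \cite{Andre} and \cite[\S3]{Moonen}.

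\subsubsection{Volumes}\label{volumes}
On an adjoint Shimura variety of neat level, measure volumes with the invariant Chern form of the canonical bundle. This bundle extends to an ample line bundle on the Baily--Borel compactification, and the volume of an irreducible subvariety equals its degree \cite{Mumford}. It is thus a positive integer.

\subsubsection{Periods and heights}\label{periods}
For a principally polarized complex abelian variety $B$, let $r(B)=1+1/\lambda$, where $\lambda$ is the length of a shortest nonzero period. If $B$ is defined over a number field $E'$, Masser's matrix lemma gives
\begin{equation}\label{matrix}
\frac1{[E':\Q]}\sum_{\sigma:E'\to\C}r(B_\sigma)^2\le C\max(1,h_F(B)).
\end{equation}
Here $h_F$ is the stable Faltings height, and $C$ depends only on $\dim B$; see \cite{Autissier}. An isogeny changes $h_F$ by at most half the logarithm of its degree \cite{Faltings}.

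On a toroidal compactification of a Siegel variety, the de~Rham bundle and the Hodge line bundle have canonical extensions. Their Hodge metrics agree with any fixed smooth metrics on these extensions up to a factor $Cr^C$. The extended Hodge line bundle is the pullback of an ample bundle on the Satake compactification. See \cite{Mumford,FC}.

\subsection{Notational conventions}\label{notations}
\emph{Until the end of Section~\ref{effective}, $E$ is a number field, and $J$ is as in Theorem~\ref{normal} and almost $\Q_\ell$-simple.} We replace $E$ by a finite extension whenever convenient. The letter $C$ denotes constants depending only on the data fixed in this subsection.

\subsubsection{General notations}
Let $G_1,\dots,G_s$ be the almost $\Q$-simple factors of $G$, with Lie algebras $\lie g_i$. As $M$ is a Mumford--Tate group, $x$ is nontrivial on each $G_i^\ad$, and $G_i(\R)$ is not compact. Let $I$ be the set of $i$ such that $J\to G_{i,\Q_\ell}^\ad$ is nontrivial, and let $N=\prod_{i\in I}G_i$. The rational hull $P$ of $J$ is connected, perfect, and contained in $N$. Our aim is to prove that $P=N$.

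\subsubsection{An auxiliary field}\label{field}
The group $J(\Q_\ell)$ may be compact, so we extend scalars. Since $J$ becomes quasi-split over an unramified extension, we can fix
\begin{equation}\label{dlarge}
d>4\dim V\,(\dim G)^2
\end{equation}
such that $J$ is isotropic over the unramified extension of $\Q_\ell$ of degree $d$.

Let $F_i=\End_{\lie g}(\lie g_i)$, a number field, and let $E_0$ be a number field containing all the $F_i$. Choose a monic rational polynomial of degree $d$ which has real roots, is irreducible modulo $\ell$, and has Galois group $\mathfrak S_d$ over $E_0$. This is possible by weak approximation, on prescribing all factorization types at primes split in $E_0$. It defines a totally real field $F$, and $F_\ell=F\otimes\Q_\ell$ is the unramified extension of degree $d$.

We write $\wh V=V\otimes F$, and we denote by $\wh G,\wh G_i,\wh N,\wh P$ the Weil restrictions of $G_F,G_{i,F},N_F,P_F$. They act on $\wh V$. As $F_i\otimes F$ is a field, $\wh G_i$ is almost $\Q$-simple. Let $x_i$ be the component of $x$ in $\wh G_i^\ad$.

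\begin{lemma}\label{intermediate}
\textup{(1)} A Lie $\Q$-subalgebra of $\wh{\lie g}$ containing $\lie g$ has the form $\bigoplus\lie g_i'$, where each $\lie g_i'$ is $\lie g_i$ or $\wh{\lie g}_i$.

\textup{(2)} An element of $\wh G(\Q)$ fixing $x_i$ acts trivially on $\wh{\lie g}_i$.
\end{lemma}
\begin{proof}
The $\lie g_i$ are pairwise non-isomorphic simple $\lie g$-modules. So the subalgebra is $\bigoplus\lie g_i\otimes_{F_i}A_i$, for $F_i$-subspaces $A_i$ with $F_i\subset A_i\subset F_i\otimes F$. Stability under brackets makes $A_i$ a ring, hence a field. By the choice of $F$ there is no proper intermediate field. This proves (1).

A rational element fixing $x_i$ centralizes the Mumford--Tate group $G_i^\ad$ of $x_i$. It thus acts trivially on $\lie g_i$, and its action on $\lie g_i\otimes F$ is $F$-linear. This proves (2).
\end{proof}

\subsubsection{The bundle of frames}\label{frames}
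Let $\wh M=M\cdot\wh G$. As $F$ is totally real, the trace of a polarization of $V$ is a polarization of $\wh V$. So $\wh M$ and the conjugacy class $\wh X$ of $x$ form a Shimura datum of Hodge type. Fix a self-dual lattice $\Lambda\subset\wh V$ and an odd prime $q\ne\ell$. In this section and the next, $K\subset\wh M(\Af)$ is the group of elements which preserve $\Lambda$ and are trivial modulo $q$. It is neat. Let $K_j\subset K$ be the subgroup of elements trivial modulo $\ell^{2j}$. We may assume that $\rho(\Gal_E)\subset K$, and that $\rho_\ell(\Gal_E)$ normalizes $J$.

The variety $S_j=\mathrm{Sh}_{K_j}(\wh M,\wh X)$ carries a principally polarized abelian scheme. Let $\cH$ be its first de~Rham homology, and $\omega$ its Hodge line bundle. Let $T_j$ be the total space of $\cH^{\oplus\dim\wh V}$, so that
\[
T_j(\C)=\wh M(\Q)\backslash\bigl(\wh X\times\wh V_\C^{\,\dim\wh V}\times\wh M(\Af)\bigr)/K_j .
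\]
We omit the index when $j=0$. These varieties and their Hecke correspondences, given by right translation, are defined over $E$.

Let $\beta$ be an $E$-basis of $H_1^{\mathrm{dR}}(A/E)\otimes_\Q F$, seen as a basis of $\wh V_\C$. Put $z_0=(x,\beta)$. The point $t_g=[z_0,g]\in T$ is algebraic for every $g\in\wh M(\Af)$. Indeed, it represents $A\otimes F$ up to isogeny, with the frame $\beta$ and the level structure given by $g$. An element $\sigma\in\Gal_E$ moves only the level structure, so
\begin{equation}\label{action}
\sigma(t_g)=t_{\rho(\sigma)g}.
\end{equation}

Let $\wh X^+$ be the component of $x$, and $\cD=\wh X^+\times\wh V_\C^{\,\dim\wh V}$. For $g\in\wh G(\Q_\ell)$, the map
\[
\pi_{g,j}:\cD\to T_j(\C),\qquad z\mapsto[z,g],
\]
is a Galois covering of a connected component. Its group is $\wh M(\Q)_+\cap gK_jg^{-1}$, where the subscript $+$ denotes the stabilizer of $\wh X^+$. Arithmetic subgroups of the torus $\wh M/\wh G$ are finite. By neatness, therefore,
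\begin{equation}\label{derived}
\wh M(\Q)\cap g'Kg^{-1}\subset\wh G(\Q)\qquad\text{for }g,g'\in\wh G(\Q_\ell).
\end{equation}

\subsubsection{Line bundles and degrees}\label{bundles}
Choose a smooth projective compactification $\ol S$ of $S$, with normal crossings boundary, mapping to a toroidal compactification of the Siegel variety. Extend $\cH$ and $\omega$ canonically. Let $\ol T$ be the projective completion of $\cH^{\oplus\dim\wh V}$ over $\ol S$, and let $\cO(1)$ correspond to the hyperplane at infinity. The map from $S$ to the Siegel variety is finite, and $\omega$ is ample on the Satake compactification. So for $\kappa$ large, the global sections of
\[
\cL=\cO(1)\otimes\omega^{\kappa}
\]
embed $T$ in a projective space. Fix such a $\kappa$.

A Hecke correspondence identifies the two pullbacks of $\cH$, with their connections and filtrations. The local monodromies are unipotent, so canonical extensions commute with pullback. Hence:
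\begin{equation}\label{invariance}
\parbox{0.85\textwidth}{the two pullbacks of $\cL$ to a suitable compactification of a Hecke correspondence are isomorphic.}
\end{equation}

Let $\ol T_j$ be the normalization of $\ol T$ in $T_j$. Fix a very ample bundle $\cM$ on $\ol T$ such that $\cM\otimes\cL^{-1}$ is globally generated. The \emph{degree} of an irreducible subvariety $Y\subset T_j$ is that of its closure for the ample pullback of $\cM$. We use B\'ezout's inequality in this form: if $Y'\subset Y$ is cut out by sections of $\cM^m$ on $\ol T_j$, then the degrees of the components of $Y'$ have sum at most $m^{\dim Y}\deg Y$.

\subsubsection{The points}\label{points}
Let $J^+\subset J(F_\ell)\subset\wh P(\Q_\ell)$ be the image of the $F_\ell$-points of the simply connected cover of $J$. Put $\Lambda_\ell=\Lambda\otimes\Z_\ell$ and
\[
B_n=\{g\in J^+:\ \ell^ng^{\pm1}\Lambda_\ell\subset\Lambda_\ell\},
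\qquad
\cN=\{[az_0,1]:\ a\in\wh N(\R)^0\}\subset T(\C).
\]
Then $B_mB_n\subset B_{m+n}$, and $g^{-1}K_ng\subset K$ for $g\in B_n$.

\section{Effective statements}\label{effective}
We prove two statements about sections of $\cL^D$ on $\ol T$. They are incompatible unless $P=N$.

\begin{proposition}[Auxiliary section]\label{auxiliary}
Suppose that $P\ne N$. For every large $n$ there are an integer $1\le D\le n^C$ and a section of $\cL^D$ which vanishes at $t_g$ for all $g\in B_n$, but does not vanish identically on $\cN$.
\end{proposition}

\begin{proposition}[Zero estimate]\label{zero}
If a section of $\cL^D$, with $D\ge1$, vanishes at $t_g$ for all $g\in B_n$, but does not vanish identically on $\cN$, then $n\le C\log 2D$.
\end{proposition}

\subsection{Heights and conjugates}
Give $\cL$ an integral model and smooth archimedean metrics. Let $h$ be the resulting absolute logarithmic height.

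\begin{lemma}\label{height}
For $n\ge1$ and $g\in B_n$ we have $h(t_g)\le Cn$.
\end{lemma}
\begin{proof}
Fix $c\in\wh G(\Q_\ell)$. By \eqref{invariance} and the functoriality of heights, $h(t_{ac})-h(t_a)$ is bounded independently of $a\in\wh M(\Af)$. This difference depends on $c$ only through $cK$, so the bound is uniform for $c$ in a compact set. By the Cartan decomposition, each element of $B_n$ is a product of at most $Cn$ elements of a fixed compact subset of $\wh G(\Q_\ell)$.
\end{proof}

Let $k=\dim\wh P$. Let $\mathbf D\subset\C^k$ be the closed unit polydisc, and $\mathbf D_0$ the polydisc of radius $e^{-2}$. Fix a holomorphic coordinate map $a:\mathbf D\to\wh P(\C)$ with $a(0)=1$. We take it small enough that $a(w)x\in\wh X^+$ for all $w$, where $\wh P(\C)$ acts on the compact dual of $\wh X^+$. By the finiteness of class numbers there is a finite set $\mathcal C\subset\wh P(\Af)$ such that
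\begin{equation}\label{classnumber}
\wh P(\Af)\subset\bigl(\wh P(\Q)\cap\wh P(\R)^0\bigr)\,\mathcal C\,K .
\end{equation}
A \emph{chart} is a map $\mathbf D\to T(\C)$ of the form $w\mapsto[\gamma a(w)z_0,c]$, with $\gamma\in\wh P(\R)^0$ and $c\in\mathcal C$. We regard the function $r$ of \ref{periods} as a function on $T(\C)$. On a chart it varies by a bounded factor.

\begin{lemma}\label{charts}
For every large $n$ there is a family of at most $n^C$ charts, on which $r\le Cn$, with the following property. For every $g\in B_n$, at least half of the points of $\Gal_E\cdot t_g$ lie in the union of the images of $\mathbf D_0$.
\end{lemma}
\begin{proof}
Let $u=\rho_\ell(\sigma)$. As $\rho(\sigma)\in K$, formula \eqref{action} gives $\sigma(t_g)=t_{ugu^{-1}}$. Since $u$ normalizes $J$, we have $ugu^{-1}\in\wh P(\Q_\ell)$. By \eqref{classnumber}, every conjugate of $t_g$ is therefore of the form $[\gamma z_0,c]$, with $\gamma\in\wh P(\R)^0$ and $c\in\mathcal C$.

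The abelian variety at $t_g$ is related to the one at $t_1$ by an isogeny of degree at most $\ell^{Cn}$. Its Faltings height is thus at most $Cn$. By \eqref{matrix}, for $n$ large, at least half of the conjugates over $E$ satisfy $r\le n$.

Fix $c$, and let $\Gamma_c=\wh P(\Q)\cap\wh P(\R)^0\cap cKc^{-1}$. As $\wh P$ is perfect, $\Gamma_c\backslash\wh P(\R)^0$ has finite volume for a left invariant metric. Suppose that $r([\gamma z_0,c])\le n$. For the Hodge norm at $\gamma x$, the unimodular lattice $c\Lambda$ has no nonzero vector shorter than $1/n$. By Minkowski's second theorem, it contains a basis of $\wh V$ with lengths at most $n^C$. So every $\delta\ne1$ in $\Gamma_c$ satisfies $\|\gamma^{-1}\delta\gamma-1\|\ge n^{-C}$, and the injectivity radius at $\Gamma_c\gamma$ is at least $n^{-C}$. By comparing volumes, a maximal $n^{-C}$-separated subset of $\{r\le n\}$ has at most $n^{C'}$ points. The charts centred at these points have the required property.
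\end{proof}

\subsection{The auxiliary section}
\begin{proof}[Proof of Proposition~\ref{auxiliary}]
The Zariski closure of $\cN$ is irreducible, and it contains $[az_0,1]$ for $a$ near $1$ in $\wh N(\C)$. Since $\beta$ is a basis, its dimension is at least $\dim\wh N\ge k+1$. So there are sections $s_0,\dots,s_{k+1}$ of $\cL$, defined over $E$, which satisfy no homogeneous polynomial relation on $\cN$.

Take the charts of Lemma~\ref{charts}. We trivialize $\cO(1)$ over $T$ by the section defining the hyperplane at infinity. On the chart attached to $\gamma$, we trivialize $\omega$ by the $\gamma$-translate of a fixed trivialization over $a(\mathbf D)x$. This generator of $\omega$ has Hodge norm bounded above and below, and the frame $\gamma a(w)\beta$ has bounded Hodge norm. By \ref{periods}, the $s_i$ become holomorphic functions on $\mathbf D$ bounded by $n^C$. For the same reason, our generator of $\cL$ has norm at most $n^C$ in the smooth metric.

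Put $m=Dn^2$. Consider the homogeneous pol\-y\-no\-mi\-als of degree $D$ in $s_0,\dots,s_{k+1}$ with integer coefficients in $[0,e^{Dn}]$. There are at least
\[
\exp\bigl(nD^{k+2}/(k+1)!\bigr)
\]
of them. For $n$ large each is bounded by $e^{2Dn}$ on every chart, and so are its Taylor coefficients at $0$. Record the coefficients of order less than $m$ on all charts, up to an error $e^{-m}$. There are at most $n^Cm^k$ coefficients, so the number of possible records is at most
\[
\exp(Cn^Cm^{k+1})\le\exp(n^{C'}D^{k+1}).
\]
If $D$ is a large fixed power of $n$, two distinct polynomials have the same record. Their difference $f$ does not vanish identically on $\cN$. On each chart,
\begin{equation}\label{small}
\sup_{\mathbf D_0}|f|\le e^{-m}\sum_{|\alpha|<m}e^{-2|\alpha|}+2e^{2Dn}\sum_{|\alpha|\ge m}e^{-2|\alpha|}\le Ce^{-m}.
\end{equation}

Suppose that $f(t_g)\ne0$ for some $g\in B_n$, and let $E'=E(t_g)$. Then
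\[
D\,h(t_g)=-\sum_v\frac{[E'_v:\Q_v]}{[E':\Q]}\log\|f(t_g)\|_v .
\]
Since $f$ has integer coefficients, the finite places contribute at least $-CD$. At every complex embedding of $E'$ we have $\log\|f(t_g)\|\le CDn$. By Lemma~\ref{charts} and \eqref{small}, for a proportion at least $1/(2[E:\Q])$ of the embeddings we have $\log\|f(t_g)\|\le-m+CDn$. With Lemma~\ref{height}, this gives
\[
\frac{Dn^2}{2[E:\Q]}\le CDn,
\]
which is false for large $n$.
\end{proof}

\subsection{Stabilizers of algebraic subsets}
Call $Z\subset\cD$ \emph{algebraic} if it is an irreducible analytic component of $\pi_{g,j}^{-1}(Y)$, for some irreducible closed subvariety $Y\subset T_{j,\C}$. Then $\pi_{g,j}(Z)=Y$. Hecke correspondences are finite \'etale, so this notion does not depend on $(g,j)$.

Let $\Delta$ be the group of $\delta\in\wh G(\Q)_+$ which satisfy $\delta Z=Z$ and lie in $K$ at all primes other than $\ell$. Put
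\[
\lie l_i=(\wh{\lie g}_i\otimes\Q_\ell)\cap\End(\Lambda_\ell),
\]
a lattice stable under $K$.

\begin{lemma}\label{stabilizer}
Let $Z$ be algebraic, with $z_0\in Z$. Suppose that $Z$ is not stable under $\wh G_{i}(\R)^0$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] $\Ad(\Delta)$ preserves the subspace $\lie g_i\subset\wh{\lie g}_i$.
\item[(b)] For all $g\in\wh G(\Q_\ell)$ and $j\ge0$, the $\Delta$-orbit of the lattice $\Ad(g)\lie l_i$ has at most $C\deg\pi_{g,j}(Z)$ elements.
\end{enumerate}
The constant is independent of $Z$, $g$ and $j$.
\end{lemma}

\begin{proof}
Fix $g$ and $j$. Put $Y=\pi_{g,j}(Z)$ and $\Delta_0=\Delta\cap gK_jg^{-1}$. If $Y^\circ$ is a smooth dense Zariski open subset of $Y$, its preimage in $Z$ is connected. Hence $\Delta_0$ is the monodromy group of $Y^\circ$.

The generic Mumford--Tate group of $Z$ contains $M$, because $z_0\in Z$. By Lemma~\ref{intermediate}(1), its derived group is $G'=\prod G'_\alpha$, where each $G_\alpha'$ is $G_\alpha$ or $\wh G_\alpha$. The group $\Delta$ normalizes $G'$. If $G'_i=G_i$, then (a) holds. Assume from now on that $G'_i=\wh G_i$.

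Let $I_Z$ be the set of $\alpha$ such that $G'_\alpha(\R)^0$ preserves $Z$. Then $i\notin I_Z$. Let
\[
Q=\prod_{\alpha\notin I_Z}\wh G_\alpha^\ad,
\]
and let $\ol\Delta_0\subset\ol\Delta$ be the images of $\Delta_0\subset\Delta$ in $Q(\Q)$. The action of $\Delta$ on $\wh{\lie g}_i$ factors through $\ol\Delta$, and $\Delta_0$ fixes $\Ad(g)\lie l_i$. So it suffices to prove that
\begin{equation}\label{index}
[\ol\Delta:\ol\Delta_0]\le C\deg Y.
\end{equation}

\smallskip\noindent\emph{Step 1: $\ol\Delta$ is discrete in $Q(\R)$.}
Let $R$ be the closure of $\Delta\cdot\prod_{\alpha\in I_Z}G'_\alpha(\R)^0$ in $\wh G(\R)$, with Lie algebra $\lie r$. It preserves $Z$ and normalizes $G'$. As $G'$ is semisimple with finite centralizer in $\wh G$, it has finite index in its normalizer. Thus $\lie r\subset\lie g'_\R$.

By \ref{monodromy}, the identity component of the Zariski closure of $\Delta_0$ is $\prod_{\alpha\in I'}G'_\alpha$ for some set $I'$. For $\alpha\notin I'$, the $\alpha$-component of the Hodge structure is constant on $Z$, equal to $x_\alpha$. Such an $\alpha$ is not in $I_Z$, and $\Delta$ acts trivially on $\wh{\lie g}_\alpha$ by Lemma~\ref{intermediate}(2). Therefore $\lie r\subset\bigoplus_{\alpha\in I'}\lie g'_{\alpha,\R}$. Being normalized by $\Delta_0$, the algebra $\lie r$ is an ideal.

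Suppose that $R$ contains a noncompact simple factor $L$ of some $G'_\alpha(\R)^0$. The covering group of $\pi_{g,j}$ meets $G'_\alpha(\R)^0$ in an arithmetic lattice $\Gamma_\alpha$. As $G'_\alpha$ is almost $\Q$-simple, $\Gamma_\alpha L$ is dense in $G'_\alpha(\R)^0$. Since $Y$ is closed, we get $G'_\alpha(\R)^0Z\subset\pi_{g,j}^{-1}(Y)$. By connectedness $G'_\alpha(\R)^0$ preserves the component $Z$, so $\alpha\in I_Z$.

Consequently $R^0$ has only compact factors outside $I_Z$, and it fixes $x_\alpha$ for every $\alpha\notin I_Z$. By Lemma~\ref{intermediate}(2), $\Delta\cap R^0$ has trivial image in $Q$. Now the elements of $\Delta$ with image in a given bounded subset of $Q(\R)$ are bounded modulo $\prod_{\alpha\in I_Z}G'_\alpha(\R)^0$. They lie in finitely many cosets of $R^0$, so they have finitely many images. This proves discreteness.

\smallskip\noindent\emph{Step 2: an upper bound for a volume.}
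Let $K_Q\subset Q(\Af)$ be the principal congruence subgroup of level $q$ for the lattice $\bigoplus_{\alpha\notin I_Z}(\wh{\lie g}_\alpha\cap\End\Lambda)$. It contains the image of $K$. Let $S_Q$ be the corresponding Shimura variety, $X_Q^+$ its symmetric domain, and $p:T_j\to T\to S_Q$ the natural map. There are finitely many possibilities for $Q$, so our constants may depend on it.

Let $Y_Q$ be the closure of $p(Y)$. Let $Z_Q\subset X_Q^+$ be the component of its preimage which contains the projection of $Z$. This projection has nonempty interior in $Z_Q$, so $Z_Q$ is stable under $\ol\Delta$.

Choose smooth dense open subsets such that $Y^\circ\to Y_Q^\circ$ is smooth and is a topological fibration. Let $\nu$ be the number of components of a fibre. The image of $\pi_1(Y^\circ)$ has index $\nu$ in $\pi_1(Y_Q^\circ)$. So $\ol\Delta_0$ has index at most $\nu$ in the monodromy group of $Y_Q^\circ$, and
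\[
\vol(\ol\Delta_0\backslash Z_Q)\le\nu\,\vol(Y_Q).
\]
Embed $S_Q$ by a fixed power of its Baily--Borel bundle. By \ref{volumes}, a general linear subspace of codimension $\dim Y_Q$ meets $Y_Q^\circ$ in at least $\vol(Y_Q)$ points. Its preimage in $Y$ has at least $\nu\,\vol(Y_Q)$ components. That preimage is cut out by sections of a fixed power of $\cM$, because $T\to S_Q$ is a fixed morphism. B\'ezout's inequality gives
\begin{equation}\label{upper}
\vol(\ol\Delta_0\backslash Z_Q)\le C\deg Y .
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
By Step~1, $\ol\Delta$ acts properly discontinuously on $Z_Q$. By Lemma~\ref{intermediate}(2), no nontrivial element fixes the projection of $x$, so the action is free almost everywhere. Hence
\[
\vol(\ol\Delta_0\backslash Z_Q)=[\ol\Delta:\ol\Delta_0]\cdot\vol(\ol\Delta\backslash Z_Q).
\]
The last volume is positive, so the index is finite. Then $\ol\Delta$ lies in a compact open subgroup of $Q(\Q_\ell)$. Substitute this subgroup for the $\ell$-component of $K_Q$. The new level contains $\ol\Delta$, and it is still neat because of the condition at $q$. The image of $Z_Q$ at the new level is a component of a Hecke translate of $Y_Q$, so it is algebraic. By \ref{volumes}, $\vol(\ol\Delta\backslash Z_Q)\ge1$. With \eqref{upper}, this proves \eqref{index}.
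\end{proof}

\subsection{The zero estimate}
\begin{proof}[Proof of Proposition~\ref{zero}]
Let $f$ be the section. Define
\[
Y_j=\{[z,a]\in T_j(\C):\ f([z,ag])=0\text{ for all }g\in B_j\}.
\]
By \eqref{invariance} and the normality of $\ol T_j$, each translate of $f$ occurring here extends to a section of $\cL^D$ on $\ol T_j$. So $Y_j$ is cut out by sections of $\cM^D$. As $[K:K_j]\le\ell^{Cj}$, B\'ezout's inequality gives
\begin{equation}\label{bezout}
\sum_{Y\text{ component of }Y_j}\deg Y\le C\ell^{Cj}D^{\dim T}.
\end{equation}
Let $e_j$ be the largest dimension of a component of $Y_j$ passing through a point $[z_0,g]$ with $g\in J^+$. Put $e_j=-1$ if there is no such component. The sequence $(e_j)$ is non-increasing, and $e_n\ge0$ by hypothesis.

Let $m\ge1$ be an integer and $b=m\dim V$. We claim that
\begin{equation}\label{claim}
e_{j+b}=e_j\ge0\quad\Longrightarrow\quad m\le C(j+\log2D).
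\end{equation}
Granting this, the sequence drops between $j$ and $C'(j+\log2D)$ as long as it is non-negative. After at most $\dim T+1$ drops it equals $-1$. This happens at an index at most $C''\log2D$, and the proposition follows.

Assume then that $e_{j+b}=e_j=e\ge0$. Choose $g_0\in J^+$ and an algebraic $Z\ni z_0$, of dimension $e$, such that $\pi_{g_0,j+b}(Z)$ is a component of $Y_{j+b}$. For $g\in B_b$, the variety $\pi_{g_0g,j}(Z)$ is contained in $Y_j$, passes through $[z_0,g_0g]$, and has dimension $e_j$. It is therefore a component of $Y_j$.

The set $Z$ is not stable under $\wh N(\R)^0$. Indeed, strong approximation in the simply connected cover of $\wh N$ gives $g_0\in\gamma K$, with $\gamma\in\wh N(\Q)\cap\wh N(\R)^0$. If $Z$ were stable, $f$ would vanish at $[az_0,g_0]=[\gamma^{-1}az_0,1]$ for all $a\in\wh N(\R)^0$, that is, on $\cN$. So Lemma~\ref{stabilizer} applies to some $i\in I$.

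Fix, independently of $f$ and $Z$, a nonzero nilpotent element $\xi\in\mathrm{Lie}(J)\otimes F_\ell$. It exists by the choice of $d$. Since $\mathrm{Lie}(J)$ is simple, $\xi$ acts nontrivially on $\wh{\lie g}_i\otimes\Q_\ell$ for every $i\in I$. Let $\cO_\ell$ be the ring of integers of $F_\ell$. After scaling $\xi$, we have $\exp(\tau\xi)\in B_b$ for all $m$ and all $\tau\in\ell^{-m}\cO_\ell$.

Let $\Theta$ be a set of representatives of $\ell^{-m}\cO_\ell/\cO_\ell$, so that $\#\Theta=\ell^{dm}$. For $\tau\in\Theta$ put
\[
c_\tau=g_0\exp(\tau\xi),\qquad Y(\tau)=\pi_{c_\tau,j}(Z),\qquad\lie l(\tau)=\Ad(c_\tau)\lie l_i .
\]
Each $Y(\tau)$ is a component of $Y_j$. The equality $\lie l(\tau)=\lie l(\tau')$ forces $\tau-\tau'$ to be bounded. So the fibres of $\tau\mapsto\lie l(\tau)$ have at most $C$ elements.

Fix $\tau$. We count the $\tau'$ such that $Y(\tau')=Y(\tau)$. For each of them there is $\delta\in\wh M(\Q)_+$ with $\delta Z=Z$ and $\delta c_\tau K_j=c_{\tau'}K_j$. By \eqref{derived}, $\delta\in\Delta$. Moreover $\lie l(\tau')=\Ad(\delta)\lie l(\tau)$.

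In case (b) of Lemma~\ref{stabilizer}, there are thus at most $C\deg Y(\tau)$ values of $\tau'$.

In case (a), $\delta$ acts on $\lie g_i\otimes F_\ell$ as $\theta\otimes1$, for some $\theta\in\GL(\lie g_i)$. The ring
\[
\lie o=\{\phi\in\End(\lie g_i\otimes\Q_\ell):\ (\phi\otimes1)\,\lie l(\tau)\subset\lie l(\tau)\}
\]
is a free $\Z_\ell$-module of rank at most $(\dim G)^2$. Since $c_\tau^{-1}c_{\tau'}\in B_b$, we have
\[
\ell^{2b}\lie l(\tau)\subset\lie l(\tau')\subset\ell^{-2b}\lie l(\tau),
\]
and so $\theta^{\pm1}\in\ell^{-2b}\lie o$. If two such elements $\theta,\theta'$ are congruent modulo $\ell^{2b}\lie o$, then $\theta^{-1}\theta'\in\lie o^\times$, and they give the same lattice. By \eqref{dlarge}, the number of values of $\tau'$ is at most
\[
C\ell^{4b(\dim G)^2}\le C\ell^{(d-1)m}.
\]

In both cases there are at most $C\ell^{(d-1)m}\deg Y(\tau)$ values of $\tau'$. Summing over the components of $Y_j$ and using \eqref{bezout}, we obtain
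\[
\ell^{dm}\le C\ell^{(d-1)m}\,\ell^{Cj}D^{\dim T}.
\]
This proves \eqref{claim}.
\end{proof}

\section{Proof of Theorems~\ref{normal} and \ref{main}}

\subsection{Number fields}
Suppose that $E$ is a number field. The almost simple factors of $J$ are normalized by the connected group $H_\ell$, and their rational hulls generate that of $J$. So we may assume that we are in the setting of \S\ref{notations}. If $P\ne N$, Propositions~\ref{auxiliary} and \ref{zero} give $n\le C\log n$ for all large $n$. Hence $P=N$, and Theorem~\ref{normal} holds over number fields.

\subsection{Finitely generated fields}
In general, spread $A$ out to an abelian scheme over a smooth geometrically connected variety $B$, defined over a number field and with function field $E$. The inclusion $E\subset\C$ is a point $b\in B(\C)$. For $b'\in B(\ol\Q)$, a path from $b'$ to $b$ identifies $H_1(A_{b'}(\C),\Q)$ with $V$. It also identifies the $\ell$-adic Galois image of $A_{b'}$ with a subgroup of that of $A$. By Hilbert's irreducibility theorem for $\ell$-adic Lie extensions \cite[\S10.6]{Serre}, we can choose $b'$ so that $A_{b'}$ and $A$ have the same group $H_\ell$.

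This group contains a subgroup of finite index of the monodromy group of $B(\C)$. So both Mumford--Tate groups contain the connected algebraic monodromy group. By \ref{monodromy}, the two Hodge structures are conjugate under its real points. The two Mumford--Tate groups are therefore equal. Thus the triple $(V,M,H_\ell)$ also arises over a number field, and Theorem~\ref{normal} is proved.\qed

\subsection{The rational hull of the Galois group}
\begin{proof}[Proof of Theorem~\ref{main}]
We use the facts in \ref{galois}. The group $H_\ell^\der$ is semisimple, so by Theorem~\ref{normal} its rational hull is a product of almost simple factors of $G$. Any remaining factor would centralize $H_\ell^\der$, whose centralizer in $G_{\Q_\ell}$ is finite. So this hull is $G$. The rational hull of $H_\ell$ thus lies between $G$ and $M$. It surjects onto $M/G$, hence equals $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classes}]
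Fix a polarization, and let $\GSp(V)$ act on $\Q(1)$ through the multiplier. The stabilizer in $\GSp(V)$ of a rational class, or of a rational subspace, is defined over $\Q$. By Theorem~\ref{main} it contains $H_\ell$ if and only if it contains $M$. This gives (1) and (2). If the Lie algebra of the connected group $H_\ell$ is defined over $\Q$, then so is $H_\ell$. In that case $H_\ell=M_{\Q_\ell}$ by Theorem~\ref{main}. The converse in (3) is clear.
\end{proof}

\section{Proof of Theorem~\ref{equi}}
The dynamical input is the focusing criterion. For real groups it is explained in the introduction of \cite{RS}. We use the following special case of its $S$-arithmetic form, which is due to Richard and Zamojski~\cite{RZ}. Nothing in the preceding sections depends on it.

\begin{theorem}[Richard--Zamojski]\label{focusing}
Let $L$ be a simply connected, almost $\Q$-simple group with $L(\R)$ not compact. Let $\Gamma\subset L(\R)\times L(\Q_\Sigma)$ be a $\Sigma$-arithmetic congruence lattice. For $p\in\Sigma$, let $L_p\subset L_{\Q_p}$ be a connected semisimple subgroup with finite centralizer. Let $\Omega$ be a compact open subgroup of $\prod L_p(\Q_p)$, and let $\mu_\Omega$ be the image of its Haar probability measure in $(L(\R)\times L(\Q_\Sigma))/\Gamma$. For a sequence $b_n\to\infty$ in $L(\Q_\Sigma)$, at least one of the following holds.
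\begin{enumerate}
\item The measures $b_n\mu_\Omega$ converge to the invariant probability measure.
\item For some proper $\Q$-subgroup $L'\subset L$, a subsequence of $(b_n)$ is bounded modulo $\prod_{p\in\Sigma}\bigcap_{u\in L_p(\Q_p)}uL'(\Q_p)u^{-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{equi}]
Let $L$ be the simply connected cover of $G$. Let $L_p$ be the identity component of the preimage of $H_p^\der$. It has finite centralizer, by \ref{galois}.

We first exclude alternative (2). If it held, then for some $p$ the algebraic group $\bigcap_uuL'_{\Q_p}u^{-1}$ would have positive dimension. Let $J$ be the image in $G_{\Q_p}$ of its identity component. It is normalized by $H_p$, since the centre of $H_p$ is central in $M_{\Q_p}$. By \ref{galois}, $JH_p$ is reductive and its centre is central in $M_{\Q_p}$. The connected normal subgroup $J$ of $JH_p$ lies in $G_{\Q_p}$, so it is semisimple. As $G$ is almost $\Q$-simple, Theorem~\ref{normal} shows that the rational hull of $J$ is $G$. But this hull lies in the image of $L'$, a contradiction.

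Let $U$ be the image of $\Gal_E$ in $M(\Q_\Sigma)$. As in \eqref{action}, $\mu_n$ is the image of the Haar measure of $U$ under $u\mapsto[x,ug_n]$. An open subgroup of $U$ is a product of pro-$p$ groups. The Lie algebra of the factor at $p$ contains the derived algebra of its algebraic envelope, which is $\mathrm{Lie}(H_p^\der)$. So $U$ contains the image of a group $\Omega$ as in Theorem~\ref{focusing}. Thus $\mu_n$ is the average over $u\in U$ of the measures $\nu(ug_n)$, where $\nu(g)$ is the image of the Haar measure of $\Omega$ under $w\mapsto[x,wg]$.

The centre of $M$ has finite class number, and the $y_n$ are distinct. Hence $g_n\to\infty$ modulo the centre. It now suffices to prove the following: for every sequence $g'_n\to\infty$ modulo the centre, a subsequence of $\nu(g_n')$ converges to the normalized volume of a connected component. Indeed, applied to all sequences $u_ng_n$ with $u_n\in U$, this shows that $\nu(ug_n)$ approaches the finite set of these volumes uniformly in $u$.

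The image of $L(\Q_\Sigma)$ and the centre generate a subgroup of finite index in $M(\Q_\Sigma)$. Using again the finiteness of the class number of the centre, we can pass to a subsequence along which
\[
[x,wg'_n]=[x,wb_n^{-1}c]\qquad(w\in\Omega).
\]
Here $c\in M(\Af)$ is fixed and $b_n\to\infty$ in $L(\Q_\Sigma)$. For a suitable congruence lattice $\Gamma$, the formula $(a,b)\Gamma\mapsto[a^{-1}x,b^{-1}c]$ defines a continuous map from $(L(\R)\times L(\Q_\Sigma))/\Gamma$ to $\mathrm{Sh}_K(M,X)(\C)$. It sends $b_n\mu_\Omega$ to $\nu(g_n')$. By strong approximation, it sends the invariant probability measure to the normalized volume of one component. Alternative (1) of Theorem~\ref{focusing} completes the proof.
\end{proof}

\end{document}
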